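\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\H}{\mathbb{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{The isoperimetric problem in boxes\\ and flat three-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}\label{sec:intro}

A region of a Riemannian manifold is called isoperimetric if its
boundary has the least area among all regions of the same volume. This
least area, as a function of the volume, is the isoperimetric profile.
The periodic isoperimetric problem asks for the isoperimetric regions
of $\R^3/\Gamma$, where $\Gamma$ is a discrete group of translations.
For a rectangular lattice, it is equivalent to the problem of
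separating a given volume in a box by a surface of least area.

The sphere--cylinder--plane conjecture predicts that the solutions in
a box, and in particular in the cube, are an eighth of a sphere, a
quarter of a cylinder and a plane; see \cite{RiRo2,HPRR,Ros,Mil}. For
the cube, this was proved for half the volume by H.~Hadwiger
\cite{Had}, for nearby volumes in \cite{AFM}, and for small volumes in
\cite{MoJo}. M.~Ritor\'e and A.~Ros \cite{RiRo2}, L.~Hauswirth,
J.~P\'erez, P.~Romon and A.~Ros \cite{HPRR}, and E.~Milman \cite{Mil}
treated sufficiently elongated lattices and explicit ranges of
volumes. The other candidates are constant mean curvature surfaces of
genus two (Lawson type) and genus three (Schwarz type), see
\cite{Rit,Ros}. They are hard to exclude because they come very close.
According to experiments reported in \cite{Ros}, a Lawson surface
enclosing volume $1/\pi$ in the unit cube has area about $1.017$,
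while the conjectured minimum is $1$. Very recently, L.~Heller,
S.~Heller and M.~Traizet \cite{HHT} found that Lawson surfaces do beat
spheres, cylinders and planes in $\T^2\times\R$ when $\T^2$ is the
hexagonal torus.

In this paper we prove the conjecture for every box and every volume.
We also treat a family of lattices with non-empty interior in the
space of all lattices. Given a basis $v_1,v_2,v_3$ of $\Gamma$, put
\[
d_1=|v_1|,\qquad d_2=\mathrm{dist}(v_2,\R v_1),\qquad
d_3=\mathrm{dist}(v_3,\R v_1+\R v_2).
\]

\begin{theorem}\label{thm:main}
  Let $\Gamma\subset\R^3$ be a lattice which has a basis with $d_1\le
  d_2\le d_3$, for instance a rectangular lattice. For $0<V\le
  d_1d_2d_3/2$, the isoperimetric profile of $\R^3/\Gamma$ is
  \[
  \min\left\{(36\pi)^{1/3}V^{2/3},\ 2\sqrt{\pi d_1V},\
    2d_1d_2\right\},
  \]
  and every isoperimetric region of volume $V$ is either:
  \begin{enumerate}
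  \item a round ball; or
  \item a solid circular cylinder; or
  \item a slab between two parallel totally geodesic tori.
  \end{enumerate}
  The same holds in $\T^2\times\R=\R^3/(\Z v_1+\Z v_2)$, for all
  $V>0$, if $d_1\le d_2$.
\end{theorem}

Some hypothesis on the lattice is necessary. Every planar lattice has
a basis with $d_2/d_1\ge\sqrt3/2$, and the extreme value $\sqrt3/2$ is
that of the counterexample in \cite{HHT}.

\begin{corollary}\label{cor:box}
  In a box with sides $a_1\le a_2\le a_3$, a set of volume $0<V\le
  a_1a_2a_3/2$ has relative perimeter at least
  \begin{equation}\label{eq:J}
    J(V)=\min\left\{(9\pi/2)^{1/3}V^{2/3},\ \sqrt{\pi a_1V},\
      a_1a_2\right\}.
  \end{equation}
  This bound is attained, and only by an eighth of a ball about a
  vertex, a quarter of a cylinder about a shortest edge, or a slab
  along a smallest face.
\end{corollary}

Our main tool is the one with which L.~Mazet, M.~M.~Rodr\'\i guez and
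H.~Rosenberg \cite{MRR} construct periodic surfaces in
$\H^2\times\R$. A piece of surface bounded by curves of planar
symmetry is conjugate to a minimal surface bounded by geodesics of the
same lengths. For constant mean curvature surfaces of $\R^3$, this
method is due to H.~B.~Lawson \cite{Law} and H.~Karcher \cite{Kar}. We
apply it to prove non-existence. The fundamental piece of a Lawson
surface is a disk, so its conjugate polygon must close up. This gives
three exact relations between the five boundary lengths, and an
isoperimetric surface cannot satisfy them. The conjugate boundary was
used in a similar spirit by K.~Gro\ss e-Brauckmann, R.~Kusner and
J.~Sullivan \cite{GKS} to bound the necksizes of triunduloids.

In Section~\ref{sec:rect}, we recall the shape of the possible
solutions in a rectangular torus and reduce the problem to two
volumes. The arguments there are essentially known
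\cite{Rit,HPRR,Ros}. In Section~\ref{sec:cube}, we solve the problem
for the cube. In Section~\ref{sec:other}, we deduce the other cases
from it. Some elementary inequalities are proved in
Appendix~\ref{app:ineq}.


\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We denote by $e_1,e_2,e_3$ the canonical basis of $\R^3$, and by
$R_i(t)$ the rotation of angle $t$ about $e_i$. Regions are closed
sets. The boundary of a region is oriented by its outward unit normal
$N=(N_1,N_2,N_3)$. We write $h$ for the sum of the principal
curvatures, so $h=2/r$ for a ball of radius $r$. The position vector
$f$ then satisfies $\Delta f=-hN$.

Suppose that an arc of length $l$ cuts off a domain of area $s$ at the
vertex of a planar quadrant. Reflecting in the two sides and applying
the isoperimetric inequality, we get
\begin{equation}\label{eq:corner}
  l^2\ge\pi s .
\end{equation}

\subsection{Conjugate minimal surface}\label{subsec:conj}

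Let $f:\Sigma\to\R^3$ be an immersed disk with $h=1$, and consider the
$\R^3$-valued $1$-form $\beta=*df$. For a positive orthonormal frame
$(X,Y)$ we have $\beta(X)=-df(Y)$ and $\beta(Y)=df(X)$. Hence
\[
d\beta(X,Y)+\beta(X)\times\beta(Y)=\Delta f+N=0 .
\]
Let us identify $v\in\R^3$ with the skew-symmetric map $w\mapsto
v\times w$. The above identity is then the Maurer--Cartan equation, so
there is a map $f^*:\Sigma\to SO(3)$ with $(f^*)^{-1}df^*=\beta$. This
is Lawson's conjugate minimal surface, in the first order description
of \cite{GKS}.

Consider a boundary arc of length $l$, with the boundary orientation,
along which the outward conormal is the constant vector $\pm e_i$. On
the unit tangent of this arc, $\beta$ takes the value $\pm e_i$. So
$f^*$ maps the arc to a geodesic, and its final value is its initial
value multiplied on the right by $R_i(\pm l)$. Therefore, if
$\partial\Sigma$ consists of such arcs, \emph{the ordered product of
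  the corresponding rotations is the identity}.

\subsection{Some results about isoperimetric regions}\label{subsec:facts}

We use the following facts about a flat three-torus $X$.
\begin{itemize}
\item Isoperimetric regions exist for every volume. Their boundaries
  are embedded real analytic surfaces of constant mean curvature. This
  is also true in $\T^2\times\R$, where these regions are bounded. See
  \cite{Mor,Ros}.
\item The profile is continuous, concave and symmetric about half the
  volume of $X$ \cite{BaPa,Ros}. So it is non-decreasing up to that
  volume.
\item The boundary of an isoperimetric region is stable: $\int|\nabla
  u|^2-|\mathrm{II}|^2u^2\ge0$ whenever $\int u=0$. Taking $u$ locally
  constant shows that a disconnected boundary is totally geodesic. A
  connected boundary is not totally geodesic, since a single totally
  geodesic torus does not bound.
\item A closed stable constant mean curvature surface of genus one in
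  $X$ is intrinsically flat \cite{RiRo1}. It is thus a quotient of a
  plane or of a circular cylinder.
\end{itemize}

We say that an isoperimetric region is \emph{standard} if its boundary
is a round sphere, a circular cylinder, or totally geodesic.
Otherwise, we call it \emph{exceptional}. By analyticity, an
isoperimetric region is standard as soon as its boundary contains an
open piece of a sphere, a circular cylinder or a plane.


\section{Exceptional regions in a rectangular torus}\label{sec:rect}

In this section, $0<a_1\le a_2\le a_3$ and
\[
X=\R^3/(2a_1\Z\times2a_2\Z\times2a_3\Z),\qquad
B=[0,a_1]\times[0,a_2]\times[0,a_3].
\]
The reflections in the faces of $B$ generate a group of order $8$
acting on $X$. Accordingly, \emph{we divide all volumes and areas in a
  rectangular torus by $8$}. With this convention the profile is a
function $I$ on $[0,|B|]$. We extend the function $J$ of \eqref{eq:J}
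by $J(|B|-V)=J(V)$. The minimum in \eqref{eq:J} passes from one term
to the next at the volumes
\[
V_1=\frac{4\pi a_1^3}{81},\qquad V_2=\frac{a_1a_2^2}{\pi}.
\]
Balls, cylinders and slabs show that $I\le J$. On the other hand,
closed geodesics of $X$ have length at least $2a_1$, and no totally
geodesic torus has less area than $\{x_3=0\}$. So a standard region of
volume $V$ has boundary area at least $J(V)$. In particular, if
$I(V)<J(V)$, every isoperimetric region of volume $V$ is exceptional.

\subsection{The fundamental piece}

Let $E\subset X$ be an exceptional region. Its boundary is connected.

We first apply Hsiang's reflection argument (see \cite{Ros}). By
continuity, there is $t$ such that the tori $\{x_i=t\}$ and
$\{x_i=t+a_i\}$ bisect the volume of $E$. Doubling each half by
reflection gives two regions with the volume of $E$, whose perimeters
add up to twice that of $E$. So both are isoperimetric. Their
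boundaries share a non-planar open piece with $\partial E$, so they
are connected and, by analyticity, equal to $\partial E$. After a
translation, $E$ is therefore symmetric in all the faces of $B$, and
$\partial E$ meets these faces orthogonally.

The function $N_i$ lies in the kernel of $\Delta+|\mathrm{II}|^2$. It
is not identically zero, since $\partial E$ would then be a circular
cylinder. By stability, $-\Delta-|\mathrm{II}|^2$ has at most one
negative eigenvalue, so Courant's theorem says that $N_i$ has at most
two nodal domains. But $N_i$ is odd under the reflection in $x_i$.
Hence it does not change sign on $\{0<x_i<a_i\}$, and by the maximum
principle it has no zero there. Translating $E$ by $a_ie_i$ if
necessary, we can assume that
\begin{equation}\label{eq:pos}
  N_i>0\quad\mbox{on }\partial E\cap\{0<x_i<a_i\},\qquad i=1,2,3.
\end{equation}
Thus $E\cap B$ is \emph{monotone}: if it contains $x$, it contains
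every $y$ with $0\le y_i\le x_i$ for all $i$.

Let $\Sigma=\partial E\cap B$. This surface is connected and contains
no vertex of $B$. By \eqref{eq:pos}, it is a graph in the direction
$(1,1,1)$, so it is a planar domain. Similarly, its intersection with
a face has no closed component. An edge of $B$ meets $\Sigma$ once if
exactly one of its endpoints is in $E$, and does not meet it
otherwise.

The vertices of $B$ lying in $E$ form a proper non-empty monotone set.
Up to replacing $E$ by its complement and $0$ by the opposite vertex,
this set consists of $0$ alone, the ends of an edge, the vertices of a
face, or $0$ with two or three of its neighbors. In these cases
$\partial\Sigma$ is a single polygon with $m=3,4,4,5,6$ sides,
respectively. So $\Sigma$ is a disk and $\chi(\partial E)=8-2m$. If
$m=3$, $\partial E$ is a round sphere by Hopf's theorem. If $m=4$, $E$
is standard by Subsection~\ref{subsec:facts}. We have obtained the
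following description.

\begin{proposition}\label{prop:piece}
  Up to a translation, an exceptional region $E$ is symmetric in the
  faces of $B$ and satisfies \eqref{eq:pos}. The surface
  $\Sigma=\partial E\cap B$ is a disk with five or six sides, and it
  meets $\partial B$ orthogonally.
\end{proposition}

\subsection{The two transition volumes}

Let $E$ be exceptional, with volume $V$ and boundary area $A=I(V)$.
The parallel surface at signed distance $t$ has area
$A+hAt+t^2\int_\Sigma K$. Let $\mathcal A(v)$ be this area as a
function of the enclosed volume $v$, for $v$ near $V$. Then
$I\le\mathcal A$ and
\[
\mathcal A(V)=A,\qquad \mathcal A'(V)=h,\qquad
(\mathcal A^2)''(V)=\frac4A\int_\Sigma K=\frac{2\pi(4-m)}{A}<0 .
\]
It follows that $(\mathcal A^{3/2})''(V)<0$ too. We draw two
consequences:
\begin{itemize}
\item[(a)] if $V<|B|/2$ then $h\ge0$, since $I$ is non-decreasing near
  $V$;
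\item[(b)] for $q\in\{3/2,2\}$ and any affine function $\alpha$, the
  function $I^q-\alpha$ does not have a local minimum at $V$.
\end{itemize}

\begin{proposition}\label{prop:two}
  Assume that no exceptional region has volume $V_1$.
  \begin{enumerate}
  \item An exceptional region of volume $V_2$ satisfies $h\le
    A/(2V_2)$.
  \item If no exceptional region has volume $V_2$ either, then there
    are no exceptional regions and $I=J$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  On $[V_1,V_2]$ we have $I(v)^2/v\le\pi a_1$, with equality at
  $V_1$. Let $\mu$ be the minimum of this quotient. If $\mu=\pi a_1$,
  it is attained at $V_2$. If $\mu<\pi a_1$, it is attained at a
  volume where $I<J$. By (b), applied to $I^2-\mu v$, this volume is
  not interior to the interval, so it is again $V_2$. Thus $\mathcal
  A(v)^2\ge\mu v$ on the left of $V_2$, with equality at $V_2$. This
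  gives $2Ah\le\mu=A^2/V_2$.

  For the second item, $J^{3/2}$ is affine on $[0,V_1]$, and $J^2$ is
  affine on $[V_1,V_2]$ and on $[V_2,|B|-V_2]$. On each of these
  intervals, the corresponding function $I^q-J^q$ is non-positive and
  vanishes at the endpoints. By (b), it has no negative minimum, so it
  vanishes identically. By (b) again, no interior point is the volume
  of an exceptional region. The remaining volumes follow by taking
  complements.
\end{proof}


\section{The isoperimetric problem in the cube}\label{sec:cube}

In this section $B=[0,a]^3$, with $a=1$ except in
Subsection~\ref{subsec:pent2}. For $a=1$ we have $V_1=4\pi/81$ and
$V_2=1/\pi$. Let $E$ be an exceptional region of volume
$V\in\{V_1,V_2\}$, placed as in Proposition~\ref{prop:piece}. We want
to reach a contradiction. We know that
\[
A\le A_0:=\sqrt{\pi V},\qquad h\ge0 .
\]
Our arguments for $V_1$ use no upper bound on $h$. So, by
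Proposition~\ref{prop:two}, we may assume that
\begin{equation}\label{eq:hbound}
  h\le\pi/2\quad\mbox{when }V=V_2 .
\end{equation}

\subsection{Flux formulas}

Let $L_i$ be the length of $\Sigma\cap\{x_i=0\}$, and $S_i$ the area
of the part of this face of $B$ which lies in $E$. Let $l_i$ and $s_i$
be the same quantities for the face $\{x_i=a\}$. We also put
\[
P_i=\int_\Sigma N_i=S_i-s_i,\qquad n_i=\int_\Sigma N_i^2 .
\]
Both are positive. Monotonicity and the Cauchy--Schwarz inequality
give
\begin{equation}\label{eq:basic}
  s_i\le V/a\le S_i,\qquad P_i^2\le An_i,\qquad n_1+n_2+n_3=A .
\end{equation}

The outward conormal of $\Sigma$ is the outward normal of $B$. So the
first variation formula for the fields $e_i$ and $x_ie_i$ reads
\[
0=l_i-L_i+hP_i,\qquad A-n_i=al_i+h\int_\Sigma x_iN_i .
\]
By the divergence theorem, the last integral is $V-as_i$. Therefore
\begin{equation}\label{eq:flux}
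  l_i-hs_i=L_i-hS_i=\frac{A-hV-n_i}{a}.
\end{equation}
The common value is the flux of the surface in the direction $e_i$, in
the sense of \cite{KKS}.

\subsection{Surfaces of Schwarz type}

\begin{claim}\label{cl:hex}
  $\Sigma$ does not have six sides.
\end{claim}

\begin{proof}
  If it does, the vertices of $B$ in $E$ are $0,e_1,e_2,e_3$, and
  $\Sigma$ cuts off a corner of each face. By \eqref{eq:corner},
  $l_i\ge\sqrt{\pi s_i}$ and $L_i\ge\sqrt{\pi(1-S_i)}$. We choose $i$
  with $n_i\le A/3$ and define
  \[
  u=\sqrt{\frac{s_i}V},\quad w=\sqrt{\frac{1-S_i}V},\quad
  p=\frac{P_i}{A_0},\quad k=\frac{hV}{A_0},\quad c=\frac{A_0}V .
  \]
  By \eqref{eq:basic}, we have $n_i\ge A_0p^2$ and
  \[
  0\le u\le1,\quad 0<p\le\frac1{\sqrt3},\quad
  u^2+cp=\frac{S_i}V\ge1,\quad w^2=\frac1V-cp-u^2 .
  \]
  Dividing \eqref{eq:flux} by $A_0$, we get
  \begin{align}
    u+k(1-u^2)&\le1-p^2,\label{eq:h1}\\
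    w-k(u^2+cp-1)&\le1-p^2.\label{eq:h2}
  \end{align}
  In particular $u\le1-p^2<1$. We multiply \eqref{eq:h1} by $u^2+cp-1$
  and \eqref{eq:h2} by $1-u^2$, and add. This eliminates $k$:
  \begin{equation}\label{eq:h3}
    (1-u^2)(w-u)\le cp\,(1-u-p^2).
  \end{equation}

  Assume $V=V_1$, so $c=9/2$. The maximum over $p\ge0$ of the
  right-hand side of \eqref{eq:h3} is $\sqrt3(1-u)^{3/2}$. Hence
  \[
  (1+u)(w-u)\le\sqrt{3(1-u)}\le\sqrt3\,(1-u/2).
  \]
  But $w^2\ge\frac{81}{4\pi}-\frac{3\sqrt3}2-u^2\ge3.8-u^2
  \ge(1.9-0.3u)^2$. So
  \[
  (1+u)(w-u)\ge(1+u)(1.9-1.3u)\ge1.9-0.7u,
  \]
  a contradiction.

  Assume $V=V_2$. Then $c=\pi$ and $w^2=\pi(1-p)-u^2$, and $k\le1/2$ by
  \eqref{eq:hbound}. Since $u^2+cp-1=\pi-1-w^2$ is non-negative,
  \eqref{eq:h2} gives
  \begin{equation}\label{eq:h4}
    w^2+2w+2p^2\le\pi+1 .
  \end{equation}
  By Claim~\ref{cl:app1}, \eqref{eq:h3} and \eqref{eq:h4} are
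  incompatible.
\end{proof}

\subsection{Surfaces of Lawson type}

So $\Sigma$ has five sides, and $E$ contains three or five vertices of
$B$. If it contains five, it contains a whole face $\{x_i=0\}$, and
$L_i=0<l_i$. This is impossible since $L_i-l_i=hP_i\ge0$. After a
permutation of the coordinates, the vertices in $E$ are then
$0,e_1,e_2$.

The face $\{x_3=1\}$ does not meet $E$, so $l_3=s_3=0$. By
\eqref{eq:flux},
\begin{equation}\label{eq:zero}
  L_3=hS_3,\qquad n_3=A-hV .
\end{equation}
In particular $h>0$.

\begin{claim}\label{cl:pent1}
  $V\neq V_1$.
\end{claim}

\begin{proof}
  Assume $V=V_1$, so $A_0=2\pi/9<0.7$. Let $p=S_3/A_0$. By
  \eqref{eq:basic} and \eqref{eq:zero}, $hV\le A_0(1-p^2)$. The
  surface cuts off a corner of area $1-S_3$ from the face
  $\{x_3=0\}$. Thus
  \[
  \sqrt{\pi(1-A_0p)}\le L_3=hA_0p\le\frac{A_0^2}{V}(p-p^3)=\pi(p-p^3).
  \]
  For $p\ge0$ we have $\pi(p-p^3)\le2\pi/(3\sqrt3)<1.21$ and
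  $p-p^3\le0.8-0.6p$. Hence
  \[
  1-0.7p\le\pi(p-p^3)^2\le1.21\,(0.8-0.6p)=0.968-0.726p,
  \]
  which is false.
\end{proof}

\subsection{The conjugate pentagon}\label{subsec:pent2}

There remains the case of five sides and $V=V_2$. We dilate by the
factor $h$ and keep the same notation. The mean curvature is now $1$,
and by \eqref{eq:hbound} the side $a$ of the cube satisfies
\[
0<a\le\pi/2,\qquad V=a^3/\pi,\qquad A\le a^2 .
\]
Exchanging $x_1$ and $x_2$ if necessary, we assume $l_2\le l_1$. Let
\[
\varphi(t)=t-\frac{t^2}\pi,\qquad g(a)=2a-\frac{3a^2}\pi .
\]
The function $\varphi$ is concave, and increasing on $[0,\pi/2]$.

The surface cuts off corners of areas $s_1$ and $s_2$ from the faces
$\{x_1=a\}$ and $\{x_2=a\}$. So $l_i-s_i\ge\varphi(l_i)$ for $i=1,2$,
by \eqref{eq:corner}. By \eqref{eq:zero}, $n_1+n_2=V$. Adding
\eqref{eq:flux} for $i=1$ and $i=2$, we obtain
\begin{equation}\label{eq:key}
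  \varphi(l_1)+\varphi(l_2)\le\frac{2A-3V}a\le g(a).
\end{equation}
This says that the two necks of the surface are thin. The conjugate
surface will show that they cannot be that thin.

Let us first bound the five lengths. For $i=1,2$, \eqref{eq:basic} and
\eqref{eq:flux} give $l_i\le(A-n_i)/a$. The arc in $\{x_i=0\}$ joins
two opposite edges of this face, and $L_i=l_i+P_i\le a+a^2$. Finally,
$L_3=P_3\le\sqrt{A(A-V)}$. Therefore
\begin{equation}\label{eq:range}
  0<l_i<a\le L_i<2\pi\quad(i=1,2),\qquad
  0<L_3\le\lambda(a):=a^2\sqrt{1-a/\pi}.
\end{equation}
The function $\lambda$ is increasing on $[0,\pi/2]$, and
$\lambda(\pi/2)<1.745$.

The oriented boundary of $\Sigma$ runs through the faces $\{x_1=a\}$,
$\{x_3=0\}$, $\{x_2=a\}$, $\{x_1=0\}$, $\{x_2=0\}$, in this order. The
conormals are $e_1,-e_3,e_2,-e_1,-e_2$. Since $\Sigma$ is a disk,
Subsection~\ref{subsec:conj} gives
\[
R_1(l_1)\,R_3(-L_3)\,R_2(l_2)=R_2(L_2)\,R_1(L_1).
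\]
The entries $(1,1)$, $(2,2)$ and $(2,1)$ of this identity are
\begin{gather}
  \cos L_2=\cos l_2\cos L_3,\qquad \cos L_1=\cos l_1\cos L_3,
  \label{eq:c1}\\
  \cos l_1\cos l_2\sin L_3=\sin l_1\sin l_2 .\label{eq:c2}
\end{gather}
The entry $(3,1)$ is $\sin L_2=\sin l_1\cos l_2\sin L_3+\cos l_1\sin
l_2$, and the entry $(2,3)$ is the same with the indices $1$ and $2$
exchanged. Using \eqref{eq:c2}, they become
\begin{equation}\label{eq:c3}
  \sin l_2=\cos l_1\sin L_2,\qquad \sin l_1=\cos l_2\sin L_1 .
\end{equation}
With \eqref{eq:range}, this shows that $L_1,L_2\in(0,\pi)$.

\begin{claim}\label{cl:small}
  $L_3>\pi/2$.
\end{claim}

\begin{proof}
  Otherwise $a\le L_2\le\pi/2$ by \eqref{eq:c1}, and \eqref{eq:c3}
  gives
  \[
  \sin l_2\ge\sin a\cos l_1 .
  \]
  Since $l_1\ge l_2$, we get $l_1\in[l_*,a)$, where $l_*=\arctan(\sin
  a)$. We also get $\varphi(l_1)+\varphi(l_2)\ge G(l_1)$, where
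  \[
  G(t)=\varphi(t)+\varphi\big(\arcsin(\sin a\cos t)\big).
  \]
  For $0<\kappa\le1$ and $0<t\le\pi/2$, the second derivative of
  $\arcsin(\kappa\cos t)$ is
  \[
  -\kappa(1-\kappa^2)\cos t\,(1-\kappa^2\cos^2t)^{-3/2}\le0 .
  \]
  So $G$ is concave on $[l_*,a]$. By Claim~\ref{cl:app2},
  \[
  G(l_*)=2\varphi(l_*)>g(a),\qquad
  G(a)\ge\varphi(a)+\varphi(\sin a\cos a)\ge g(a).
  \]
  Hence $G(l_1)>g(a)$, which contradicts \eqref{eq:key}.
\end{proof}

We are left with $\pi/2<L_3<1.745$. Since $\lambda(1.46)<1.56$, we
have $a>1.46$, and so $g(a)<g(1.46)<0.89$. Besides, $\sin L_3>0.984$
and $-0.175<\cos L_3<0$. By \eqref{eq:c2},
\[
\cos(l_1+l_2)=\cos l_1\cos l_2\,(1-\sin L_3)<0.016,
\]
so $l_1+l_2>1.55$. If $l_2\ge0.15$, the monotonicity and concavity of
$\varphi$ give
\[
\varphi(l_1)+\varphi(l_2)\ge\varphi(1.4)+\varphi(0.15)>0.91,
\]
contrary to \eqref{eq:key}. Thus $l_2<0.15$ and $l_1>1.4$. By
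\eqref{eq:c1}, we have $L_2>\pi/2$ and $|\cos L_1|<0.03$, so
$L_1<1.61$.

Let $(0,0,z_0)$ and $(0,a,z_1)$ be the endpoints of the arc of length
$L_1$. The arc of length $l_2$ joins the second point to $\{x_3=0\}$,
so $z_1<0.15$. By monotonicity,
\[
az_0\ge S_2\ge P_2=L_2-l_2>\pi/2-0.15,
\]
so $z_0>0.9$. Then $L_1^2>1.46^2+0.75^2>1.64^2$, a contradiction.

We have proved that no exceptional region has volume $V_1$ or $V_2$,
so Proposition~\ref{prop:two} applies. Now any set of finite perimeter
in $B$ extends by reflections to a set in $X$ whose normalized
perimeter is its relative perimeter. This yields the following result.

\begin{proposition}\label{prop:cube}
  A cubic torus has no exceptional region, and
  Corollary~\ref{cor:box} holds for the cube.
\end{proposition}


\section{Other flat tori}\label{sec:other}

\subsection{Rectangular tori}

We return to the notation of Section~\ref{sec:rect}. Assume that $E$
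is an exceptional region of volume $V_1$ or $V_2$, placed as in
Proposition~\ref{prop:piece}. We are going to compare it with subsets
of the unit cube.

If the volume is $V_1$, we dilate $E\cap B$ by $1/a_1$. If it is
$V_2$, we first stretch the coordinate $x_1$ by the factor
$a_2/a_1\ge1$, and then dilate by $1/a_2$. The stretching multiplies
volumes by $a_2/a_1$, and areas by at most $a_2/a_1$. In both cases we
get a monotone set $E'$ in a box $[0,1]\times[0,b_2]\times[0,b_3]$
with $b_2,b_3\ge1$. Its volume $V$ is $4\pi/81$ or $1/\pi$,
respectively. Its relative boundary $\Sigma'$ has area at most
$\sqrt{\pi V}=cV$, where $c=\sqrt{\pi/V}$.

We split this box into $Q=[0,1]^3$ and the two possibly empty boxes
\[
B_2=[0,1]\times(1,b_2]\times[0,1],\qquad
B_3=[0,1]\times[0,b_2]\times(1,b_3].
\]
Consider a section of $E'\cap B_j$ by a plane $\{x_j=t\}$, $t>1$. It
lies in a rectangle with sides at least $1$, and by monotonicity its
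area $\sigma$ is at most $V\le1/\pi$. If $\sigma>0$, its relative
boundary either joins two opposite sides, or cuts off a corner of area
at least $\sigma$. In both cases its length is at least
$\sqrt{\pi\sigma}\ge c\sigma$. By the coarea formula,
\[
\mathrm{Area}(\Sigma'\cap B_j)\ge c\,|E'\cap B_j|,\qquad j=2,3.
\]

Let $V'=|E'\cap Q|\in(0,V]$, and let $J_Q$ be the function
\eqref{eq:J} of the unit cube. The quotient $J_Q(v)/v$ is strictly
decreasing and equals $c$ at $V$. So Proposition~\ref{prop:cube} gives
\[
\mathrm{Area}(\Sigma'\cap Q)\ge J_Q(V')\ge cV',
\]
and the last inequality is strict unless $V'=V$. The three lower
bounds add up to $cV$, so they are all equalities. Hence $V'=V$, and
$E'\cap Q$ is a minimizer in the cube.

If $V=4\pi/81$, then $\partial E$ contains a piece of a sphere or of a
circular cylinder, so $E$ is standard. If $V=1/\pi$, then $\Sigma'\cap
Q$ is a cylinder or a plane parallel to a coordinate axis. The
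stretching preserves parallelism to the axes, so this contradicts
\eqref{eq:pos}. By Proposition~\ref{prop:two}, we conclude:

\begin{proposition}\label{prop:rect}
  A rectangular torus has no exceptional region, and $I=J$.
\end{proposition}

Corollary~\ref{cor:box} follows by reflection, as for the cube.

\subsection{Symmetrization and proof of Theorem~\ref{thm:main}}

Let $X=\R^3/\Gamma$ be a flat torus and $v$ a primitive vector of
$\Gamma$. The closed geodesics parallel to $v$ fiber $X$ over a flat
two-torus $Y$. Let $\widehat X=Y\times(\R/|v|\Z)$. To a set $E\subset
X$ we associate the set $\widehat E\subset\widehat X$ whose fibers are
arcs centered at $0$, of the same lengths as those of $E$. The
fibration is locally a Riemannian product, so Steiner's inequality
applies (see \cite{MHH}). The volume is preserved, and the perimeter
over any Borel subset of $Y$ does not increase. Thus the profile of
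$X$ is at least that of $\widehat X$.

\begin{claim}\label{cl:steiner}
  If the two profiles coincide and $\widehat X$ has no exceptional
  region, then $X$ has none.
\end{claim}

\begin{proof}
  Let $E\subset X$ be isoperimetric. Then $\widehat E$ is
  isoperimetric, hence standard, and the two perimeters agree over
  every open subset of $Y$. It suffices to find an open piece of
  $\partial E$ congruent to a piece of $\partial\widehat E$.

  This is clear if $\partial E$ is everywhere tangent to the fibers,
  since $E$ and $\widehat E$ are then the preimages of the same subset
  of $Y$. Otherwise, Sard's theorem gives a disk of $Y$ over which
  $\partial E$ consists of the graphs of functions $u_1<\dots<u_{2r}$,
  with $r\ge1$. There we have
  \[
  \sum_j\sqrt{1+|\nabla u_j|^2}\ge
  \sqrt{4r^2+\Big|\sum_j(-1)^j\nabla u_j\Big|^2}.
  \]
  The area element of $\partial\widehat E$ is the right-hand side with
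  $4r^2$ replaced by $4$. Equality forces $r=1$ and $\nabla
  u_1=-\nabla u_2$, so the two boundaries are congruent over the disk.
\end{proof}

Now let $\Gamma$ be as in Theorem~\ref{thm:main}. We apply the above
construction to $v_1$, and then to the component of $v_2$ orthogonal
to $v_1$. We arrive at the rectangular torus with sides $d_1\le d_2\le
d_3$. By Proposition~\ref{prop:rect}, the profile of this torus is the
function in the statement, which is thus a lower bound for the profile
of $X$.

This bound is attained in $X$. Indeed, the non-zero vectors of
$\Gamma$ have length at least $d_1$, and the required balls have
radius at most $d_1/3$. The vectors of $\Gamma\setminus\Z v_1$ are at
distance at least $d_2$ from $\R v_1$, and the required cylinders
about this axis have radius at most $d_2/\pi$. So these balls and
cylinders are embedded. Finally, the slabs parallel to $v_1$ and $v_2$
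have boundary area $2d_1d_2$.

The three tori therefore have the same profile. By
Claim~\ref{cl:steiner}, used twice, every isoperimetric region of $X$
is standard. A totally geodesic boundary has only two components,
since several parallel slabs can be merged into one. The complement of
a ball or of a cylinder has too large an area when its volume is at
most $|X|/2$. This proves the theorem for three-tori.

In $\T^2\times\R$, the same balls, cylinders and slabs are available.
An isoperimetric region is bounded, so for large $d_3$ it embeds in
$\T^2\times(\R/d_3\Z)$ and fills less than half of it. Its boundary
area is at most the value in the statement, so it is isoperimetric in
this three-torus. This finishes the proof of
Theorem~\ref{thm:main}.\qed


\appendix

\section{Some elementary inequalities}\label{app:ineq}

Here we prove the two facts used in Section~\ref{sec:cube}.

\begin{claim}\label{cl:app1}
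  Let $0<p\le1/\sqrt3$, $0\le u\le1-p^2$ and
  $w=\sqrt{\pi(1-p)-u^2}$. If $w^2+2w+2p^2\le\pi+1$, then
  \[
  (1-u^2)(w-u)>\pi p\,(1-u-p^2).
  \]
\end{claim}

\begin{proof}
  The quantity $w^2+2w+2p^2$ decreases in $u$. It also decreases in
  $p$, because $4p<\pi$. At $(p,u)=(1/\sqrt3,0.28)$ it is larger than
  $4.15$. So the hypothesis implies $u>0.28$.

  The point $(p,u)$ then lies in the convex pentagon with vertices
  \[
  (0,0.28),\quad(0,1),\quad(0.29,1),\quad(0.58,0.67),\quad(0.58,0.28).
  \]
  The convex function $(1.83-u/2-p)^2+u^2+\pi p$ is less than $3.14$
  at each vertex. Hence $w\ge1.83-u/2-p$.

  Assume that the conclusion fails, and put $q=(1+u)(1.83-1.5u)>0$ and
  $C=(1-u)(\pi+1+u)$. Then
  \[
  (1-u)\,q\le Cp-\pi p^3\le\left(\frac{4C^3}{27\pi}\right)^{1/2}.
  \]
  So $D=q^2-0.0472\,(1-u)(4.142+u)^3$ is non-positive. On the other
  hand, expanding $D$ and using $u^3\ge1.6u^2-0.64u$, we find
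  \begin{align*}
    D&\ge-0.006+u\,(2.13-3.54u-0.46u^2+2.29u^3)\\
    &\ge-0.006+u\,(2.13-5.0056u+3.204u^2)\\
    &\ge-0.006+0.17u>0 .\qedhere
  \end{align*}
\end{proof}

\begin{claim}\label{cl:app2}
  Let $\varphi(t)=t-t^2/\pi$. For $0<a\le\pi/2$,
  \[
  2\varphi(\arctan(\sin a))>2a-\frac{3a^2}\pi,\qquad
  \varphi(\sin a\cos a)\ge a-\frac{2a^2}\pi .
  \]
\end{claim}

\begin{proof}
  Denote by $\Phi(a)$ and $g(a)$ the two sides of the first
  inequality. The function $\Phi$ is concave and increasing. We have
  $\arctan(\sin a)\ge\sin a-a^3/3\ge a-a^3/2$. So, for $a\le0.4$,
  \[
  \Phi(a)-g(a)\ge\frac{a^2}\pi\left(1-\pi a+2a^2-\frac{a^4}2\right)>0,
  \]
  since the last factor is decreasing there and exceeds $0.05$ at
  $0.4$. Next, we have the following values, with error less than
  $10^{-4}$:
  \[
  \begin{array}{c|cccccc}
    a&0.4&0.5&0.6&0.7&0.8&0.9\\ \hline
    \Phi(a)&0.6549&0.7669&0.8598&0.9361&0.9980&1.0479\\
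    g(a)&0.6472&0.7613&0.8562&0.9321&0.9888&1.0265
  \end{array}
  \]
  At each of these points $\Phi-g>0.003$. Between two consecutive
  points, $\Phi$ lies above its chord, while $g$ exceeds its chord by
  at most $0.03/(4\pi)<0.0024$. So $\Phi>g$ on $[0.4,0.9]$. For
  $a\ge0.9$, we have $\Phi(a)\ge\Phi(0.9)>\pi/3=\max g$.

  Both sides of the second inequality are invariant under
  $a\mapsto\pi/2-a$, so we assume $a\le\pi/4$. Since
  $a-2a^3/3\le\sin a\cos a\le a$, the left-hand side is at least
  $a-2a^3/3-a^2/\pi$. This is enough for $a\le0.45<3/(2\pi)$. On
  $[0.45,\pi/4]$, the left-hand side is concave, and it exceeds the
  right-hand side by more than $0.02$ at both endpoints. The
  right-hand side exceeds its chord by at most
  $(\pi/4-0.45)^2/(2\pi)<0.018$.
\end{proof}


\end{document}
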